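\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathbb W}
\newcommand{\Oc}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Kbar}{\overline K}
\newcommand{\Dif}{\mathfrak D}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
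\numberwithin{equation}{section}
\title{On Hensel's lemma and Fontaine's ramification bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S15, 14B12, 14F20, 14H37, 14L15, 14L30}
\keywords{Wild ramification, Hensel's lemma, fixed locus,
finite flat group scheme, lifting problem, Witt vectors}

\begin{document}

\begin{abstract}
We prove a sharp form of Hensel's lemma for singular schemes over
$p$-adic rings, and with it extend Fontaine's ramification bound from
commutative finite flat group schemes to the $\ell$-adic cohomology of
arbitrary proper schemes with smooth generic fibre. In particular, the
bound holds with its original constant for noncommutative group schemes
and for fixed loci of finite groups. We also show that a curve with
automorphisms which lifts to characteristic zero does so over a ring
whose different is bounded in terms of the order of the group.
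\end{abstract}

\maketitle

\section{Introduction}

Ramification bounds for finite flat group schemes go back to Fontaine
\cite{Fon85} and Abrashkin \cite{Abr87}. A later geometric treatment is
given in \cite{AS02,Hat06}. Let $K$ be a complete discretely valued field
of characteristic $0$ with perfect residue field of characteristic $p$,
ring of integers $\Oc$ and absolute ramification index $e$. Normalize the
valuation by $v(p)=1$, and let $\Gamma^u$ be the upper ramification groups
of $\Gamma=\Gal(\Kbar/K)$. For a nonzero nonunit $a\in\Oc$, put
\[
 m(a):=v(a)+\frac1{p-1},\qquad u(a):=e\,m(a)-1 .
\]
Fontaine proved that $\Gamma^u$ acts trivially on the $\Kbar$-points of
an $\Oc$-algebra $R$ for $u>u(a)$, under three hypotheses
\cite[Proposition~1.7]{Fon85}:
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
\item $R$ is finite, flat and locally a complete intersection.
\item The module $\Omega_{R/\Oc}$ is killed by $a$.
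\item The module $\Omega_{R/\Oc}$ is flat over $R/aR$.
\end{enumerate}
These hold, with $a=p^n$, for the $p^n$-torsion of an abelian scheme.
Every \emph{commutative} finite flat group scheme killed by $p^n$ embeds
in such a torsion subgroup, and Fontaine's theorem follows.

The problem we address is whether the bound survives without
commutativity, without (iii), and in positive dimension. We show that it
does, with the same constant.

The obstruction lies in Hensel's lemma. If $a$ kills the obstructions to
lifting points, Newton's method in the style of \cite{Elk73} turns a
solution modulo $b$ into a true solution when $v(b)>2v(a)$. Fontaine needs
the threshold $v(b)>m(a)$, and he uses (iii) to reach it. We reach it from
the following condition alone.

Call an $\Oc$-algebra $R$ \emph{$a$-smooth} if $a$ kills the class of every
square-zero extension of $R$. Call a separated $\Oc$-scheme of finite type
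$a$-smooth if it is covered by spectra of such algebras. Every separated
scheme of finite type with smooth generic fibre is $a$-smooth for some
$a$. We show in Section~\ref{sec:smooth} that one can take
\begin{itemize}[leftmargin=*,itemsep=3pt]
\item any constant $a$ in the Jacobian ideal, for a hypersurface;
\item $a=p^n$, for a finite flat group scheme killed by $p^n$,
commutative or not;
\item $a=|G|$, for the fixed locus of a finite group $G$ on a smooth
scheme.
\end{itemize}

The first half of the paper, Part~\ref{part:lifting}, concerns the lifting
of points.

\begin{theorem}\label{thm:intro-lifting}
Let $\X$ be an $a$-smooth $\Oc$-scheme and $L/K$ a finite extension.
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
\item If $b\in\Oc_L$ and $v(b)>m(a)$, every point of $\X(\Oc_L/b)$ is
congruent modulo $b/a$ to a point of $\X(\Oc_L)$.
\item If the residue field is algebraically closed, every point of
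$\X(\Oc_L)$ has the same reduction as a point of $\X(\Oc_E)$, for some
finite extension $E/K$ whose different satisfies $v(\Dif_{E/K})\le m(a)$.
\end{enumerate}
\end{theorem}

These statements are Corollary~\ref{cor:hensel} and
Proposition~\ref{prop:different}. They also hold for deformation rings.
Thus a curve of genus at least two with an action of $G$ lifts to
characteristic zero as soon as it lifts modulo an element of valuation
greater than $m(|G|)$. It then lifts over a ring whose different has
valuation at most $m(|G|)$, whatever the genus
(Theorem~\ref{thm:curves}). For cyclic $G$ this gives a quantitative form
of the theorem of Obus, Wewers and Pop \cite{OW14,Pop14}. It falls short
of the conjecture that roots of unity suffice; see
Section~\ref{subsec:open}.

Part~\ref{part:ramification} contains the main result.

\begin{theorem}\label{thm:intro-ram}
Let $\X$ be a proper $a$-smooth $\Oc$-scheme and let $\ell\ne p$ be prime.
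For $u>u(a)$, the group $\Gamma^u$ acts trivially on
$H^i(\X_{\Kbar},\Z/\ell^r)$ for all $i$ and $r$. In particular, for
$n\ge1$ and
\[
 u>e\Bigl(n+\frac1{p-1}\Bigr)-1,
\]
the group $\Gamma^u$ acts trivially
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
\item on $J(\Kbar)$, for every finite flat group scheme $J$ over $\Oc$
killed by $p^n$;
\item on the $\ell$-adic cohomology of $\Y^G_{\Kbar}$, for every finite
group $G$ with $v(|G|)=n$ acting on a smooth separated $\Oc$-scheme $\Y$
with proper fixed locus.
\end{enumerate}
\end{theorem}

The proof is completed in Theorem~\ref{thm:ram} and
Corollary~\ref{cor:ram}. For every group $G$ of order divisible by $p$,
the constants in Theorems~\ref{thm:intro-lifting}(i) and
\ref{thm:intro-ram} are optimal already for fixed loci of $G$
(Section~\ref{subsec:sharp}).

Besides \cite{Fon85}, the closest published results known to us concern
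fields of moduli of three-point covers. Their ramification was bounded in
terms of a Sylow $p$-subgroup by Beckmann \cite{Bec89} when it is trivial,
by Wewers \cite{Wew03} when it has order $p$, and by Obus
\cite{Obu12,Obu13} in many cases where it is cyclic. Those proofs analyse
stable reduction. The constant $m(p^n)$ also occurs in the work of Dwork
and Robba on radii of convergence \cite{DR79}.

Our proofs borrow several ideas. A vector field which agrees to first
order with the Euler field of a submanifold gives a retraction onto it
\cite{BLM19}. We expand its flow as a binomial series, a device familiar
from $p$-adic dynamics \cite{Poo14}. Measuring ramification by tubular
neighbourhoods is due to Abbes and Saito \cite{AS02}. The principle that
bounded ramification depends only on a truncation of $\Oc$ is Deligne's
\cite{Del84}. We apply it through tilting \cite{Sch12,KL15}; perfectoid
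families of close fields also appear in \cite{LH24}.

\subsection*{Outline}
Section~\ref{sec:smooth} introduces $a$-smoothness and treats the three
examples. Section~\ref{sec:hensel} constructs the retraction, and
Section~\ref{sec:actions} applies it to representations and to curves.
Section~\ref{sec:tubes} bounds the ramification in the cohomology of a
tube. Section~\ref{sec:bound} deduces the main theorem and shows that it
is sharp.

\section*{Notation}

We keep $K,\Oc,e,v$ and $\Gamma$ as above, and put $|x|=p^{-v(x)}$.
The residue field is $k$, a uniformizer is $\pi$, and $C$ is the completion
of $\Kbar$. The upper numbering is that of \cite[Chapter~IV]{Ser79};
Fontaine's indices are larger by one. The letter $a$ denotes a nonzero
element of $\pi\Oc$, so that $m(a)>1/e$ and $u(a)>0$.

The letter $G$ denotes a finite group whose order $N$ is divisible by $p$,
and $n=v(N)$. Derivations and group actions are $\Oc$-linear. We write $y$
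for a tuple $(y_1,\dots,y_d)$ and $\B^d$ for the closed unit polydisc.
Cohomology is \'etale cohomology, and $\Lambda=\Z/\ell^r$ with $\ell\ne p$.

\part{Lifting}\label{part:lifting}

\section{Smoothness up to a scalar}\label{sec:smooth}

This section expresses $a$-smoothness through a single derivation and
finds that derivation in our examples.

\subsection{Euler presentations}

\begin{definition}
An $\Oc$-algebra $R$ is \emph{$a$-smooth} if, for every surjection of
$\Oc$-algebras $R'\to R$ whose kernel $M$ has square zero, there is a
derivation $\delta:R'\to M$ with $\delta(x)=ax$ for all $x\in M$.
\end{definition}

Such a derivation is the same as a splitting of the pushout of $R'$ along
$a:M\to M$. So this is the condition of the introduction.

\begin{lemma}\label{lem:criterion}
Let $A$ be a smooth $\Oc$-algebra and $R=A/I$. Then $R$ is $a$-smooth if
and only if there is a derivation $\overline D:A\to I/I^2$ with
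$\overline Df=af$ for $f\in I$.
\end{lemma}

\begin{proof}
For necessity, use the extension $A/I^2\to R$. Conversely, given $R'$,
lift $A\to R$ to $\phi:A\to R'$. Then $\phi(I)\subseteq M$, $\phi(I^2)=0$
and $R'=\phi(A)+M$. Put
\[
 \delta(\phi(h)+x):=\phi(\overline Dh)+ax\qquad(h\in A,\ x\in M).
\]
If $\phi(h)+x=0$, then $h\in I$ and the right side is $a\phi(h)+ax=0$.
Hence $\delta$ is well defined. The Leibniz rule follows from that for
$\overline D$ and from $M^2=0$.
\end{proof}

The derivation $\overline D$ extends to localizations and to extensions of
scalars. So $a$-smoothness of algebras of finite type is preserved by
inverting an element and by enlarging $K$.

\begin{definition}
An \emph{Euler presentation of weight $a$} of $R$ is an isomorphism
$R\cong A/I$, with $A=\Oc[y]$ or $A=\Oc[[y]]$, together with a derivation
$D=\sum_ih_i\,\partial/\partial y_i$ of $A$ such that
\begin{equation}\label{eq:euler}
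 D(A)\subseteq I,\qquad (D-a)(I)\subseteq I^2 .
\end{equation}
\end{definition}

Every $a$-smooth algebra of finite type has one. Indeed, write
$R=\Oc[y]/I$, take $\overline D$ from Lemma~\ref{lem:criterion}, and let
$h_i\in I$ lift $\overline Dy_i$.

\begin{example}\label{ex:hypersurface}
Let $R=\Oc[y]/(F)$ and suppose that
$a=c_0F+\sum_ic_i\,\partial F/\partial y_i$ with $c_i\in\Oc[y]$.
Then $D=F\sum_ic_i\,\partial/\partial y_i$ satisfies $DF=aF-c_0F^2$.
Thus $R$ is $a$-smooth.
\end{example}

\begin{remark}
Let $R=\Oc[y]/I$ have smooth generic fibre. The differential
$I/I^2\to R^d$ has a left inverse after inverting $p$. Clearing
denominators, and then killing the $p$-power torsion of $I/I^2$, shows that
$R$ is $a$-smooth for some power $a$ of $p$.
\end{remark}

\subsection{Finite flat group schemes}

A group scheme is \emph{killed by $p^n$} if its $p^n$-th power map factors
through the unit section. This map need not be a homomorphism.

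\begin{proposition}\label{prop:groups}
A finite flat local complete intersection $R$ over $\Oc$ with
$a\,\Omega_{R/\Oc}=0$ is $a$-smooth. In particular, every finite flat group
scheme $J$ killed by $p^n$ is $p^n$-smooth.
\end{proposition}

\begin{proof}
Write $R=A/I$ with $A=\Oc[y]$, and consider the exact sequence
\[
 I/I^2\xrightarrow{\ \iota\ }\Omega_{A/\Oc}\otimes_AR
 \longrightarrow\Omega_{R/\Oc}\longrightarrow0 .
\]
The algebra $R[1/p]$ is \'etale over $K$, so $\iota[1/p]$ is injective.
The module $I/I^2$ is projective over $R$, hence torsion free, so $\iota$
is injective. Its cokernel is killed by $a$. Therefore
$\overline Dh:=\iota^{-1}(a\,dh)$ is defined, and
Lemma~\ref{lem:criterion} applies.

A finite flat group scheme is a local complete intersection, because its
fibres are \cite[VII$_{\mathrm B}$, 5.5.1]{SGA3}. Its module of
differentials is pulled back from the cotangent module $\omega_J$ at the
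unit section. The $p^n$-th power map acts on $\omega_J$ as multiplication
by $p^n$. Hence $p^n\omega_J=0$.
\end{proof}

\subsection{Fixed loci}

If $G$ acts on a ring $A$, the fixed locus in $\Spec A$ is defined by the
ideal $I_G$ generated by all $gh-h$. It need not be flat over $\Oc$.

\begin{proposition}\label{prop:fixed}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
\item If $G$ acts on a smooth separated $\Oc$-scheme $\Y$ and $\Y^G$ is
of finite type, then $\Y^G$ is $N$-smooth.
\item If $G$ acts on $A=\Oc[[y]]$, then $A/I_G$ has an Euler presentation
of weight $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), intersecting the translates of an affine neighbourhood of a fixed
point reduces us to $\Y=\Spec A$. Put $I=I_G$. For each $g$, the map
$h\mapsto h-gh$ is a derivation $A\to I/I^2$, since $g$ is the identity
modulo $I$. Hence so is
\[
 \overline Dh:=Nh-\sum_{g\in G}gh .
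\]
For $f=g_0h-h$ we have $\sum_ggf=0$, and thus $\overline Df=Nf$. The
restriction of $\overline D$ to $I$ is $A$-linear, so this holds for all
$f\in I$. Now apply Lemma~\ref{lem:criterion}.

For (ii), take $h_i=\sum_g(y_i-gy_i)$. Automorphisms of $A$ are continuous,
so $gh=h(gy)$. Taylor's formula gives $Dh\equiv Nh-\sum_ggh\pmod{I^2}$,
and the same computation proves \eqref{eq:euler}.
\end{proof}

\section{Hensel's lemma}\label{sec:hensel}

\subsection{Why Newton's method loses a factor of two}

Starting from a solution modulo $b$, one Newton step moves the point by
$b/a$ and leaves an error of size $(b/a)^2$. This is an improvement only if
$v(b)>2v(a)$. For the equation $y^N=1+b$ one does better with the binomial
series for $(1+b)^{1/N}$, which converges for $v(b)>m(N)$. An Euler
presentation provides such a series in general. We expand the operator
$(1+s)^{D/a}$ in powers of $s$ and evaluate at $s=-1$.

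\subsection{The binomial retraction}

Fix an Euler presentation $R=A/I$ of weight $a$. On $A[1/p]$, put
\[
 \Delta_j:=\binom{D/a}{j}=\frac{D(D-a)\cdots(D-(j-1)a)}{j!\,a^j}
 \qquad(j\ge0).
\]

\begin{lemma}\label{lem:binomial}
For $h,h'\in A$, $f\in I$ and $j\ge0$, one has
\begin{gather}
 j!\,a^j\Delta_jh\in I^j,\qquad
 j!\,a^j\sum_{i=0}^j(-1)^i\Delta_if\in I^{j+1},\label{eq:filtration}\\
 \Delta_j(hh')=\sum_{i=0}^j\Delta_ih\cdot\Delta_{j-i}h'.\label{eq:leibniz}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:euler} and the Leibniz rule, $(D-ia)(I^i)\subseteq I^{i+1}$
for all $i\ge0$. This gives the first inclusion. It also gives the second,
by the polynomial identity
\[
 \sum_{i=0}^j(-1)^i\binom{X}{i}=(-1)^j\,\frac{(X-1)\cdots(X-j)}{j!}.
\]
Multiplication intertwines $D\otimes1+1\otimes D$ with $D$. Thus
\eqref{eq:leibniz} is Vandermonde's identity for the commuting operators
$(D/a)\otimes1$ and $1\otimes(D/a)$.
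\end{proof}

\begin{theorem}\label{thm:retraction}
Let $B$ be a commutative nonarchimedean Banach $K$-algebra, and let
$\rho<p^{-m(a)}$. Let $\phi:A\to B$ be an $\Oc$-algebra homomorphism with
$\|\phi(h)\|\le1$ for $h\in A$ and $\|\phi(f)\|\le\rho$ for $f\in I$. Then
\begin{equation}\label{eq:psi}
 \psi(h):=\sum_{j\ge0}(-1)^j\phi(\Delta_jh)
\end{equation}
converges and defines an $\Oc$-algebra homomorphism $\psi:R\to B$ with
\[
 \|\psi(h)-\phi(h)\|\le\rho/|a|\qquad(h\in A).
\]
If $\beta:B\to B'$ is a continuous homomorphism of Banach $K$-algebras and
$\beta\phi(I)=0$, then $\beta\psi=\beta\phi$.
\end{theorem}

\begin{proof}
Put $\gamma=\rho\,p^{m(a)}<1$. We have $\|\phi(f)\|\le\rho^j$ for
$f\in I^j$, and $v(j!)\le(j-1)/(p-1)$ for $j\ge1$. Hence
\eqref{eq:filtration} gives
\[
 \|\phi(\Delta_jh)\|\le\frac{\rho^j}{|j!\,a^j|}
 \le\frac{\rho}{|a|}\,\gamma^{j-1}\qquad(j\ge1).
\]
This proves convergence and the estimate. The map $\psi:A\to B$ is
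$\Oc$-linear and unital, and it is multiplicative by \eqref{eq:leibniz}.
For $f\in I$, the second inclusion in \eqref{eq:filtration} bounds the
$j$-th partial sum of \eqref{eq:psi} by $\rho^2\gamma^{j-1}/|a|$. Thus
$\psi(f)=0$. Finally, $\Delta_jh\in I[1/p]$ for $j\ge1$, which gives the
last assertion.
\end{proof}

When $A=\Oc[[y]]$, homomorphisms from $R$ to local rings are understood to
be local.

\begin{corollary}\label{cor:hensel}
Let $L/K$ be finite and $b\in\Oc_L$ with $v(b)>m(a)$. Every $\Oc$-algebra
homomorphism $R\to\Oc_L/b$ is congruent modulo $b/a$ to an $\Oc$-algebra
homomorphism $R\to\Oc_L$.
\end{corollary}

\begin{proof}
Lift the images of the $y_i$ to obtain $\phi:A\to\Oc_L$, and apply the
theorem with $B=L$ and $\rho=|b|$.
\end{proof}

\subsection{Points over fields of small different}

\begin{proposition}\label{prop:different}
Suppose that $k$ is algebraically closed. Let $x:R\to\Oc_L$ be an
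$\Oc$-algebra homomorphism, with $L/K$ finite. There are a finite extension
$E/K$ with $v(\Dif_{E/K})\le m(a)$ and an $\Oc$-algebra homomorphism
$R\to\Oc_E$ inducing the same map $R\to k$ as $x$.
\end{proposition}

\begin{proof}
Enlarge $L$ so that $t=[L:K]$ is divisible by $p(p-1)$. Then $et\,m(a)$ is
an integer divisible by $p$, and it exceeds $t$. Write
\[
 et\,m(a)+1=ct+s,\qquad 0\le s<t .
\]
Then $c\ge1$ and $s\equiv1\pmod p$.

Write $\Oc_L=\Oc[X]/(f)$, with $f=\sum f_iX^i$ an Eisenstein polynomial of
degree $t$ and root $\alpha$. The nonzero terms of $f'(\alpha)$ have
distinct valuations, so
\begin{equation}\label{eq:different}
 v(\Dif_{L/K})=v(f'(\alpha))\le v(f_s)+\frac{s-1}{et}.
\end{equation}
If $v(f_s)\le c/e$, the right side is at most $m(a)$, and we take $E=L$.

Otherwise, let $E=K(\alpha')$, where $\alpha'$ is a root of the Eisenstein
polynomial $f+\pi^cX^s$. Its coefficient of $X^s$ has valuation $c/e$. So
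\eqref{eq:different}, applied to this polynomial, gives
$v(\Dif_{E/K})\le m(a)$. The element $b=f(\alpha')=-\pi^c\alpha'^s$ has
valuation $m(a)+1/(et)$, and $\alpha\mapsto\alpha'$ defines a map
$\Oc_L\to\Oc_E/b$. Compose it with $x$ and apply
Corollary~\ref{cor:hensel}.
\end{proof}

A point with values in a local ring factors through an affine chart. So the
last two results prove Theorem~\ref{thm:intro-lifting}.

\section{Lifting of group actions}\label{sec:actions}

\subsection{Representations}

For $\mathcal H=\mathrm{GL}_d$ and $v(b)>2n$, the following statement goes
back to Maranda \cite{Mar53}.

\begin{corollary}
Let $\mathcal H$ be a smooth affine group scheme over $\Oc$, and let
$b\in\Oc$ with $v(b)>n+1/(p-1)$. Every homomorphism
$G\to\mathcal H(\Oc/b)$ is congruent modulo $b/N$ to a homomorphism
$G\to\mathcal H(\Oc)$.
\end{corollary}

\begin{proof}
Let $\Y\cong\mathcal H^{N-1}$ be the scheme of maps $c:G\to\mathcal H$ with
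$c(1)=1$. The rule $(gc)(h)=c(hg)c(g)^{-1}$ defines an action of $G$ on
$\Y$, whose fixed points are the homomorphisms. Apply
Proposition~\ref{prop:fixed}(i) and Corollary~\ref{cor:hensel}.
\end{proof}

\subsection{Curves with automorphisms}

In this subsection $k$ is algebraically closed and $\Oc=W(k)$. Let $X$ be a
smooth projective connected curve over $k$ of genus at least two, and let
$G\subseteq\operatorname{Aut}(X)$. A \emph{lift} of $(X,G)$ to a local
$\Oc$-algebra with residue field $k$ is a smooth proper curve over it with
an action of $G$, whose special fibre is $(X,G)$. See \cite{BM00} for the
deformation theory of such pairs.

\begin{theorem}\label{thm:curves}
The following conditions are equivalent.
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
\item $(X,G)$ lifts to $\Oc_L$ for some finite extension $L/K$.
\item $(X,G)$ lifts to $\Oc_L/b$ for some finite extension $L/K$ and some
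$b$ with $v(b)>n+1/(p-1)$.
\item $(X,G)$ lifts to $\Oc_E$ for some finite extension $E/K$ with
$v(\Dif_{E/K})\le n+1/(p-1)$.
\end{enumerate}
One can take the same field $L$ in {\rm(i)} and {\rm(ii)}.
\end{theorem}

\begin{proof}
Since $H^0(X,T_X)=H^2(X,T_X)=0$, the deformations of $X$ are
pro-represented by a power series ring $A=\Oc[[y]]$. The group $G$ acts on
$A$ by changing the identification of the special fibre with $X$. A
deformation is fixed by $g$ exactly when $g$ extends to it. The extension
is unique because $H^0(X,T_X)=0$, so the extensions of all $g\in G$ form an
action. Hence $R=A/I_G$ pro-represents the deformations of $(X,G)$.

By Grothendieck's existence theorem, lifts to $\Oc_L$ correspond to local
homomorphisms $R\to\Oc_L$. By Proposition~\ref{prop:fixed}(ii), $R$ has an
Euler presentation of weight $N$. Corollary~\ref{cor:hensel} gives
(ii)$\Rightarrow$(i), Proposition~\ref{prop:different} gives
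(i)$\Rightarrow$(iii), and (iii)$\Rightarrow$(ii) is clear.
\end{proof}

\begin{example}
If $p$ is odd and $(X,G)$ lifts to $W(k)/p^{n+1}$, then it lifts to $W(k)$.
For $p=2$, a lift to $W(k)/2^{n+2}$ suffices.
\end{example}

Obus, Wewers and Pop proved that (i) holds whenever $G$ is cyclic
\cite{OW14,Pop14}. Their proof does not bound the ring in terms of $G$.

\begin{corollary}\label{cor:oort}
If $G$ is cyclic, then $(X,G)$ lifts to the ring of integers of a finite
extension $E/K$ with $v(\Dif_{E/K})\le n+1/(p-1)$.\qed
\end{corollary}

\part{Ramification}\label{part:ramification}

\section{The cohomology of tubes}\label{sec:tubes}

In this section $k$ is algebraically closed. Fix polynomials
$F_1,\dots,F_\nu\in\Oc[y]$ and a rational number $\lambda>1/e$. The
\emph{tube}
\[
 T:=\{y\in\B^d_K:\ v(F_j(y))\ge\lambda\text{ for all }j\}
\]
is a Weierstrass domain defined over $K$. No smoothness is required of the
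equations.

\begin{theorem}\label{thm:tube}
If $u\ge e\lambda-1$, then $\Gamma^u$ acts trivially on $H^i(T_C,\Lambda)$
for all $i$.
\end{theorem}

We will join the identity to a given $\sigma\in\Gamma^u$ by a family of
fields, parametrized by a disc, over which the tube becomes constant after
tilting.

\subsection{The disc attached to an automorphism}

Let $M/K$ be a finite Galois extension, $\alpha$ a uniformizer of $M$, and
$f\in\Oc[X]$ its minimal polynomial. It is an Eisenstein polynomial. For
$\sigma\in\Gamma$, put
\[
 x(z):=\alpha+(\sigma\alpha-\alpha)z\in\Oc_M[z].
\]

\begin{lemma}\label{lem:disc}
If $u\ge0$ and $\sigma\in\Gamma^u$, every coefficient of $f(x(z))$ has
valuation at least $(u+1)/e$.
\end{lemma}

\begin{proof}
Let $v_M$ be the valuation with $v_M(\alpha)=1$, and put
$i(\tau)=v_M(\tau\alpha-\alpha)$ for $\tau\in\Gal(M/K)$. Let $w$ be the
lower index corresponding to $u$, so that $i(\sigma)\ge w+1$. The Gauss
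valuation of
$f(x(z))=\prod_\tau\bigl(\alpha-\tau\alpha+(\sigma\alpha-\alpha)z\bigr)$,
measured by $v_M$, is
\[
 \sum_\tau\min\{i(\tau),i(\sigma)\}
 \ge\sum_\tau\min\{i(\tau),w+1\}=[M:K](u+1).
\]
The last equality is \cite[IV, \S3, Lemma~3]{Ser79}.
\end{proof}

\subsection{A family of untilts}\label{subsec:untilts}

We use the following published facts.
\begin{enumerate}[label=(P\arabic*),leftmargin=*,itemsep=3pt]
\item Let $(S[1/\varpi],S)$ be a perfectoid Huber pair of characteristic
$p$, with pseudo-uniformizer $\varpi$. If $\eta\in p+[\varpi]W(S)$ and
$B=W(S)/\eta$, then $(B[1/[\varpi]],B)$ is a perfectoid Huber pair with
tilt $(S[1/\varpi],S)$. This construction is functorial
\cite[Theorem~6.2.11]{SW20}.
\item Tilting identifies, functorially, the underlying topological spaces
and the \'etale sites of a perfectoid space and of its tilt
\cite[Theorems~6.3 and 7.12]{Sch12}. No perfectoid base field is needed
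\cite{KL15}, \cite[Lectures~6 and 7]{SW20}.
\item If an affinoid adic space is the limit of affinoid rigid spaces in
Huber's sense, its cohomology is the colimit of their cohomologies. We need
this for $T_C\sim\varprojlim_MT_M$ \cite[\S2.4]{Hub96} and for perfectoid
limits \cite[Corollary~7.18]{Sch12}.
\item For an affinoid rigid space $V$ over $C$, the pullback
$H^i(V,\Lambda)\to H^i(V\times\B^1,\Lambda)$ is an isomorphism
\cite[\S6]{JP96}.
\end{enumerate}

Fix $M$, $\alpha$ and $\sigma\in\Gamma^u$, with $u\ge e\lambda-1$. Choose
$\varpi,\pi^\flat,b^\flat\in\Oc_{C^\flat}$ with
\[
 \varpi^\sharp=\alpha,\qquad(\pi^\flat)^\sharp=\pi,\qquad
 v\bigl((b^\flat)^\sharp\bigr)=\lambda .
\]
Then $\varpi$ divides $\pi^\flat$, and $b^\flat/\pi^\flat$ is topologically
nilpotent. For a perfect $k$-algebra $P$, write
$\W(P)=W(P)\otimes_{W(k)}\Oc$. Put
\[
 S:=\Oc_{C^\flat}\langle z^{1/p^\infty},y^{1/p^\infty}\rangle,\qquad
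 B:=\Oc_C\langle z^{1/p^\infty},y^{1/p^\infty}\rangle .
\]
The ring $\W(S)$ is $\pi$-torsion free and $\pi$-adically complete, with
$\W(S)/\pi=S$. In particular $[\varpi]$ and $[b^\flat/\pi^\flat]$ lie in its
Jacobson radical. Fontaine's surjection $\theta:\W(S)\to B$ has kernel
generated by $\xi:=\pi-[\pi^\flat]$, as one checks modulo $\pi$.

Since $\alpha$ divides $x(z)$, we can choose $\widetilde x\in[\varpi]\W(S)$
with $\theta(\widetilde x)=x(z)$. Define
\[
 \xi':=f(\widetilde x),\qquad B':=\W(S)/\xi'.
\]
The ring $B'$ is an $\Oc_M$-algebra through $\alpha\mapsto\widetilde x$.
Finally, put $S_0=\Oc_{C^\flat}\langle y^{1/p^\infty}\rangle$. For
$t\in\{0,1\}$, let $\operatorname{ev}_t:\W(S)\to\W(S_0)$ be induced by
sending every $z^{1/p^j}$ to $t$.

\begin{lemma}\label{lem:untilt}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
\item The ideals $(\xi,[b^\flat])$ and $(\xi',[b^\flat])$ of $\W(S)$ are
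equal, and $\pi$ is a unit multiple of $[\pi^\flat]$ in $B'$.
\item For $t=0,1$, the element $\operatorname{ev}_t(\xi')$ generates the
ideal $(\xi)$ of $\W(S_0)$.
\item The pair $(B'[1/p],B')$ is perfectoid, with tilt $(S[1/\varpi],S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disc}, $\theta(\xi')$ is divisible by
$\theta([b^\flat])$. So we can write
\begin{equation}\label{eq:xi}
 \xi'=w_1\xi+w_2[b^\flat].
\end{equation}
We have $f(0)=\varepsilon\pi$ with $\varepsilon\in\Oc^\times$. Reducing
\eqref{eq:xi} modulo $[\varpi]$ gives $\pi(w_1-\varepsilon)=[\varpi]w_3$
for some $w_3$. As $\varpi$ is not a zero divisor in $S$, the element $w_3$
is divisible by $\pi$. Hence $w_1\equiv\varepsilon\pmod{[\varpi]}$, and
$w_1$ is a unit. This proves the equality of ideals. In $B'$, equation
\eqref{eq:xi} reads
$\pi=[\pi^\flat]\bigl(1-[b^\flat/\pi^\flat]w_2/w_1\bigr)$, which completes
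(i).

For (ii), note that $\theta(\operatorname{ev}_t\xi')=f(x(t))=0$, since
$x(0)=\alpha$ and $x(1)=\sigma\alpha$. Thus $\operatorname{ev}_t(\xi')$ is
a multiple of $\xi$. The preceding argument, in $\W(S_0)$ and with $w_2=0$,
shows that it is a unit multiple.

For (iii), let $\eta$ be the norm of $\xi'$ for the finite free extension
$\W(S)/W(S)$. Modulo $[\varpi]$ it equals the norm of $\varepsilon\pi$,
which is $p$ times a unit of $W(k)$. The finite $W(S)$-module $B'$ is
generated by $1$, by Nakayama's lemma and $B'/[\varpi]=S/\varpi$. The
annihilator of a cyclic module is its Fitting ideal, which here is
$(\eta)$. Hence $B'=W(S)/\eta$, and (P1) applies. By (i), inverting
$[\varpi]$ in $B'$ is the same as inverting $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tube}}

Let $c\in H^i(T_C,\Lambda)$ and $\sigma\in\Gamma^u$. By (P3), the class $c$
comes from a class $c_M$ on $T_M$, for some finite Galois extension $M/K$.
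Apply Section~\ref{subsec:untilts} to $M$ and $\sigma$. The Teichm\"uller
elements $[y_1],\dots,[y_d]$ map each of the three spaces
\[
 \Spa(B[1/p],B),\qquad\Spa(B'[1/p],B'),\qquad
 \Spa C\langle y^{1/p^\infty}\rangle
\]
to $\B^d_K$. Let $U$, $U'$ and $\widetilde T$ be the respective preimages
of $T$, and let $q:\widetilde T\to T_C$ be the projection.

\emph{The spaces $U$ and $U'$ have the same tilt.}
A point of $\Spa(S[1/\varpi],S)$ is given by a map $S\to\kappa^+$ to a
valuation ring in a perfectoid field. The corresponding points of the two
untilts have valuation rings $\W(\kappa^+)/\xi$ and $\W(\kappa^+)/\xi'$.
In both rings $\pi$ is a unit multiple of $[\pi^\flat]$. So the conditions
defining $T$ say that $[b^\flat]$ divides every $F_j([y])$. For $U$ this
means $F_j([y])\in(\xi,[b^\flat])\W(\kappa^+)$, and for $U'$ it means
$F_j([y])\in(\xi',[b^\flat])\W(\kappa^+)$. These conditions agree by
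Lemma~\ref{lem:untilt}(i). Thus (P2) gives an isomorphism
\begin{equation}\label{eq:tilt}
 H^i(U',\Lambda)\cong H^i(U,\Lambda).
\end{equation}

\emph{Two fibres of $U'$ give $c$ and $\sigma c$.}
By Lemma~\ref{lem:untilt}(ii), each $\operatorname{ev}_t$ induces maps
$s_t:\widetilde T\to U$ and $s'_t:\widetilde T\to U'$ with the same tilt.
Hence \eqref{eq:tilt} identifies $(s_t')^*$ with $s_t^*$. Since $B'$ is an
$\Oc_M$-algebra, $U'$ maps to $T_M$. Let $c'$ be the pullback of $c_M$ to
$U'$. Along $s'_t$, the field $M$ is embedded in $C$ by
$\alpha\mapsto x(t)$. This is the inclusion for $t=0$ and is $\sigma$ for
$t=1$. Therefore
\begin{equation}\label{eq:fibres}
 (s'_0)^*c'=q^*c,\qquad(s'_1)^*c'=q^*(\sigma c).
\end{equation}

\emph{The two fibres of $U$ give the same class.}
Let $T_j\subseteq\B^d_C$ be the preimage of $T_C$ under
$y\mapsto y^{p^j}$. Then
\[
 \widetilde T\sim\varprojlim_jT_j,\qquad
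 U\sim\varprojlim_j\,(T_j\times\B^1).
\]
By (P3) and (P4), every class on $U$ is pulled back from some $T_j$. The
composite of $s_t$ with $U\to T_j$ does not depend on $t$. Hence
$s_0^*=s_1^*$, and \eqref{eq:fibres} gives $q^*c=q^*(\sigma c)$.

\emph{The map $q^*$ is injective.}
The map $q_j:T_j\to T_C$ is finite and surjective, and the $p$-group
$\mu_{p^j}^d$ acts transitively on its geometric fibres. Averaging over
this group exhibits $\Lambda$ as a direct summand of
$q_{j*}\Lambda=Rq_{j*}\Lambda$. So every $q_j^*$ is injective, and so is
$q^*$ by (P3). Thus $\sigma c=c$.\qed

\section{The ramification bound}\label{sec:bound}

\subsection{Proper schemes}

\begin{theorem}\label{thm:ram}
Let $\X$ be a proper $a$-smooth $\Oc$-scheme. For $u>u(a)$, the group
$\Gamma^u$ acts trivially on $H^i(\X_{\Kbar},\Lambda)$ for all $i$.
\end{theorem}

\begin{proof}
Replacing $K$ by its completed maximal unramified extension changes neither
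$\Gamma^u$ nor the cohomology. So we may assume that $k$ is algebraically
closed. Choose a rational number $\lambda$ with $m(a)<\lambda\le(u+1)/e$.

First let $\Spec R\subseteq\X$ be an $a$-smooth affine open subset, with an
Euler presentation $R=\Oc[y]/(F_1,\dots,F_\nu)$. Let $Z\subseteq\B^d_K$ be
the affinoid defined by the $F_j$, and let $T\supseteq Z$ be the tube of
Section~\ref{sec:tubes}. Apply Theorem~\ref{thm:retraction} to the natural
map from $\Oc[y]$ to the reduced affinoid algebra of $T$, with its supremum
norm and $\rho=p^{-\lambda}$. We obtain a morphism $T\to Z$ over $K$. It is
the identity on $Z$, by the last assertion of that theorem. Hence
\[
 H^i(Z_C,\Lambda)\longrightarrow H^i(T_C,\Lambda)
\]
is injective and $\Gamma$-equivariant. By Theorem~\ref{thm:tube}, the group
$\Gamma^u$ acts trivially on $H^i(Z_C,\Lambda)$.

Since $\X$ is proper, there is a specialization morphism
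$\operatorname{sp}$ from the \'etale site of $\X_C^{\mathrm{an}}$ to the
Zariski site of $\X_k$. The preimage of $\Spec R/\pi R$ is $Z_C$. Algebraic
and analytic cohomology agree \cite[Theorem~3.7.2]{Hub96}, so we have an
equivariant spectral sequence
\[
 H^s(\X_k,R^t\!\operatorname{sp}_*\Lambda)
 \Longrightarrow H^{s+t}(\X_{\Kbar},\Lambda),
\]
where the left side is Zariski cohomology. The $a$-smooth affine open
subsets form a basis of the topology. Hence $\Gamma^u$ acts trivially on
the sheaves $R^t\!\operatorname{sp}_*\Lambda$, and therefore unipotently on
the finite $\ell$-group $H^i(\X_{\Kbar},\Lambda)$. Its image is thus an
$\ell$-group. But $\Gamma^u$ is a pro-$p$ group, since $u>0$. So the image
is trivial.
\end{proof}

\subsection{Group schemes and fixed loci}

\begin{corollary}\label{cor:ram}
Let $u>e\bigl(n+1/(p-1)\bigr)-1$.
\begin{enumerate}[label=(\roman*),leftmargin=*,itemsep=3pt]
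\item If $J$ is a finite flat group scheme over $\Oc$ killed by $p^n$, then
$\Gamma^u$ acts trivially on $J(\Kbar)$.
\item If $G$ acts on a smooth separated $\Oc$-scheme $\Y$ and $\Y^G$ is
proper, then $\Gamma^u$ acts trivially on $H^i(\Y^G_{\Kbar},\Z_\ell)$. In
particular it preserves every geometric connected component of the fixed
locus, and it fixes every isolated fixed point.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:ram} with Propositions~\ref{prop:groups} and
\ref{prop:fixed}, and pass to the limit over $r$. The statements on points
and components are the case $i=0$.
\end{proof}

\begin{remark}
For a finite $a$-smooth algebra $R=\Oc[y]/I$, and hence for (i), no tilting
is needed. Assume that $k$ is algebraically closed. Let $P:R\to\Oc_M$ be a
point, and write $P(y_i)=P_i(\alpha)$ with $P_i\in\Oc[X]$. Given
$\sigma\in\Gamma^u$ with $u>u(a)$, define
$\phi:\Oc[y]\to M\langle z\rangle$ by $\phi(y_i)=P_i(x(z))$. Then
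$\phi(I)\subseteq f(x(z))\Oc_M[z]$. Lemma~\ref{lem:disc} and
Theorem~\ref{thm:retraction} give a map $\psi:R\to M\langle z\rangle$ with
values $P$ at $z=0$ and $\sigma P$ at $z=1$. Its image is algebraic over
$M$ and so consists of constants. Thus $\sigma P=P$.
\end{remark}

\subsection{Sharpness}\label{subsec:sharp}

\begin{example}
Let $G$ be any group of order $N$ divisible by $p$, and let $K/\Q_p$ be
finite, with $\mu_{p^n}\subset K$ and $e>1$. For $q\in\Oc^\times$, let $G$
permute the coordinates of the smooth scheme
\[
 \Y_q=\Bigl\{(y_g)_{g\in G}\in\mathbb G_m^{N}:\ \prod_gy_g=q\Bigr\}.
\]
The fixed locus is the finite scheme $y^N=q$. Put $s=pe/(p-1)-1$. This
integer is prime to $p$ and exceeds $e/(p-1)$.

First take $q=(1+\pi^s)^{p^{n-1}}$. Then $v(q-1)=m(N)-1/e$, so $y=1$ is a
fixed point to this precision. The unit $1+\pi^s$ is not a $p$-th power,
because $p\nmid s$ and $s<pe/(p-1)$. As $\mu_{p^n}\subset K$, it follows
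that $q$ is not a $p^n$-th power. So there is no fixed point over $K$.
Since $e$ can be arbitrarily large, $m(N)$ cannot be replaced by a smaller
constant in Theorem~\ref{thm:intro-lifting}(i).

Next take $q=1+\pi$. The extension $K(q^{1/p})/K$ has ramification break
$s$. For $j>e/(p-1)$, the $p$-th power map carries $1+\pi^j\Oc$ onto
$1+\pi^{j+e}\Oc$. By local class field theory, the last upper break of
$K(q^{1/p^n})/K$ is therefore $s+(n-1)e=u(N)$. So $\Gamma^{u(N)}$ moves a
fixed point.
\end{example}

\begin{example}
Equality also occurs in positive degree. For $p=2,3$, let $\X$ be the
Weierstrass cubic $y^2=x^3+p$ over $\Z_p$. On the affine chart,
$p^2=py^2-px^3$ lies in the ideal $(2y,3x^2)$, and $\X$ is smooth along the
section at infinity. Thus $\X$ is $p^2$-smooth by
Example~\ref{ex:hypersurface}. The reduction has type II, and the
discriminant is $-432p^2$. By Ogg's formula the conductor exponent is $6$
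for $p=2$ and $5$ for $p=3$. The two-dimensional representation
$H^1(\X_{\Kbar},\Q_\ell)$ therefore has Swan conductor $4$, respectively
$3$. In both cases this is $2u(p^2)$, the largest value that
Theorem~\ref{thm:ram} allows.
\end{example}

\subsection{Lifting over cyclotomic rings}\label{subsec:open}

A refinement of Oort's conjecture predicts that a cyclic action always
lifts to $W(k)[\zeta_{p^n}]$. This holds for $n\le2$ \cite{SOS89,GM98}. The
different of that ring has valuation $n-1/(p-1)$, so
Corollary~\ref{cor:oort} comes within $2/(p-1)$ of the predicted value.
Proposition~\ref{prop:different} gives no control on the degree of $E$,
however, and we do not prove the refinement.

\section*{Use of AI tools}

This paper, including its proofs, was produced by a language model and has
not been refereed. Most references, and the numbering of statements within
them, are quoted from memory.

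\end{document}
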